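\documentclass{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hol}{hol}

\title{Sharp scalar curvature bounds in codimension one and the Hopf invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

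\begin{document}
\maketitle

\begin{abstract}
We determine how much positive scalar curvature is compatible with a homotopically non-trivial map from a closed oriented three-manifold to the two-sphere.
If the scalar curvature is at least $2$, every area non-increasing map to the unit sphere is null-homotopic, unless the manifold is a product $\bS^2\times\bS^1$.
This is a codimension-one counterpart of Llarull's theorem that covers all homotopy classes, including those detected only by the Hopf invariant or by torsion.
The constant is optimal already on the three-sphere.
The proof rests on a difference equation for the eta invariants of flat line bundles.
We also obtain sharp bounds for maps of spin manifolds to $\CP^n$ with non-zero Hopf invariant and, under a restriction on torsion, to spheres of higher dimension.
\end{abstract}

\section{Introduction}

A classical theorem of Llarull \cite{Llarull} says that a spin manifold cannot be at the same time larger and more curved than the round sphere. More precisely, let $M$ be a closed connected spin manifold of dimension $n\ge3$ and let $f:M\to\bS^n$ be an area non-increasing map to the unit sphere. If the scalar curvature satisfies
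\begin{equation}\label{eq:llarull}
  \Sc\ge n(n-1)\qquad\mbox{on}\qquad M\,,
\end{equation}
then either $f$ is null-homotopic or it is an isometry.
The result has been extended to other targets by Goette and Semmelmann \cite{GS}, and to pointwise conditions by Listing \cite{Listing}. Proofs by spectral flow and further generalizations are given in \cite{LSW,Baer,LZ}, and the spin assumption has recently been removed for distance non-increasing maps in \cite{WWXZ}. We refer to \cite{Gromov23} for an overview.

According to Gromov's width conjecture \cite{Gromov86,Gromov23}, a manifold with $\Sc\ge1$ is within bounded distance of a complex of codimension two. In particular, sufficiently contracting maps should be null-homotopic also in \emph{codimension one}, that is, when the target is $\bS^n$ and $\dim M=n+1$. The width bound is known in dimension three \cite{GL83,LM} and has been announced in higher dimensions in \cite{OpenAI}. However, it constrains lengths rather than areas, and it does not give the optimal constant. The product $\bS^n\times\bS^1$ suggests the following sharp form.

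\begin{quote}
\emph{Let $M$ be closed and oriented, of dimension $n+1$, with $\Sc>n(n-1)$. Is every area non-increasing map $M\to\bS^n$ null-homotopic?}
\end{quote}

If $f$ pulls back the volume form to a non-zero real cohomology class, the question is within reach of existing methods. On spin manifolds one reduces it to Llarull's argument by means of a map to the circle (cf.\ \cite{HSS}), and for $n=2$ one can also use minimal surfaces or harmonic maps \cite{BBN,Stern}. The difficulty lies in the remaining classes. For $n=2$, by Pontryagin's classification \cite{Pontryagin}, these are described by torsion in $H^2(M;\bZ)$ and by the Hopf invariant. To the best of our knowledge, the question was open even for $M=\bS^3$.

Our main result answers it affirmatively for $n=2$, for every $M$ and every homotopy class, and describes the case of equality. The point is that the connection which $f$ induces on the tautological line bundle can be scaled to a flat one without increasing its curvature. This provides a path between two \emph{flat} connections of rank two along which the Dirac operator stays invertible, and the Hopf invariant appears as a second difference of eta invariants.

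\section{Main results}

All manifolds and maps are smooth, and $M$ is closed, connected, oriented and Riemannian. If $\lambda_1\ge\lambda_2\ge\dots$ are the singular values of $df$, the \emph{area dilation} of $f$ is the continuous function
\[
  a_f:=\lambda_1\lambda_2=\|\ext^2df\|\,.
\]
Thus $f$ is area non-increasing if and only if $a_f\le1$.

\subsection{Maps from three-manifolds to the two-sphere}

Let $\omega$ be the area form of the unit sphere $\bS^2$, so that $a_f=|f^*\omega|$ for $f:M\to\bS^2$. Our result only requires a pointwise comparison between $\Sc$ and $a_f$.

\begin{theorem}\label{thm:three}
Let $\dim M=3$ and $f:M\to\bS^2$. Assume that $\Sc>0$ and
\begin{equation}\label{eq:main}
  \Sc\ge2\,a_f\qquad\mbox{on}\qquad M\,.
\end{equation}
Then exactly one of the following holds:
\begin{enumerate}
\item[(i)] $f$ is null-homotopic;
\item[(ii)] $M$ is a Riemannian product $\Sigma\times\bS^1$, where $\Sigma$ is a two-sphere of Gauss curvature $K>0$ and the circle has arbitrary length, and $f(x,t)=\varphi(x)$ for a diffeomorphism $\varphi:\Sigma\to\bS^2$ with $a_\varphi=K$.
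\end{enumerate}
\end{theorem}

In particular, if $\Sc\ge2$ and $f$ is area non-increasing, then $f$ is null-homotopic unless $\Sigma$ is the unit sphere and $\varphi$ preserves areas. The proof is presented in Section~\ref{sec:three}.

Since both sides of \eqref{eq:main} scale in the same way, the theorem has a conformally invariant formulation. Recall that the Yamabe constant is
\[
  Y(M):=\inf_{u\ne0}\ \|u\|_{L^6}^{-2}\int_M\big(8|\nabla u|^2+\Sc u^2\big)\,.
\]

\begin{corollary}\label{cor:spectral}
Let $\dim M=3$ and let $f:M\to\bS^2$ be homotopically non-trivial. Then the lowest eigenvalue of $-8\Delta+\Sc-2a_f$ in $L^2(M)$ is non-positive. Moreover,
\begin{equation}\label{eq:yamabe}
  \|f^*\omega\|_{L^{3/2}}\ge\tfrac12\,Y(M)
  \qquad\mbox{and}\qquad
  \int_M\big(|df|^2+|f^*\omega|^2\big)\ge\max\{Y(M),0\}^{3/2}\,.
\end{equation}
\end{corollary}

The last integral is the Faddeev--Skyrme energy, so this is a bound of the type of Vakulenko and Kapitanskii \cite{VK}, valid in any geometry. On the round sphere better constants follow from the curl--Sobolev inequality of Wang and Zhang \cite{WZ}.

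\subsection{The Hopf invariant in higher dimensions}

We endow $\CP^n$ with the Fubini--Study metric of holomorphic sectional curvature $4$, whose scalar curvature is $4n(n+1)$. Let $\Omega$ be the positive multiple of the K\"ahler form that represents a generator of $H^2(\CP^n;\bZ)$. If $\dim M=2n+1$ and $f:M\to\CP^n$ is such that $f^*\Omega=db$ is exact, the \emph{Hopf invariant} of $f$ is Whitehead's integral \cite{Whitehead}
\begin{equation}\label{eq:hopf}
  h(f):=\int_Mb\wedge(db)^n\,.
\end{equation}
It does not depend on the primitive $b$, and it is a homotopy invariant. If $\pi:\bS^{2n+1}\to\CP^n$ is the Hopf fibration and $F:M\to\bS^{2n+1}$, then $h(\pi\circ F)=\pm\deg F$. For $n=1$ we identify $\CP^1$ with $\bS^2$ up to scaling, so that $\Omega=\omega/4\pi$.

\begin{theorem}\label{thm:cpn}
Let $M$ be spin, $\dim M=2n+1$, and let $f:M\to\CP^n$ be such that $f^*\Omega$ is exact. If
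\begin{equation}\label{eq:cpn}
  \Sc>4n(n+1)\,a_f\qquad\mbox{on}\qquad M\,,
\end{equation}
then $h(f)=0$.
\end{theorem}

For $f=\pi\circ F$ this is a version of Llarull's theorem in which only the \emph{horizontal} part of $dF$ is controlled. The map $F$ may stretch arbitrarily along the Hopf fibres. We prove it in Section~\ref{ss:cpn}.

\subsection{Spheres of higher dimension}

For $n\ge3$ the group $\pi_{n+1}(\bS^n)$ is $\bZ_2$, and it is detected by a mod $2$ index. This gives the following answer to the question of the Introduction, which covers all simply connected spin manifolds.

\begin{theorem}\label{thm:stable}
Let $M$ be spin, $\dim M=n+1\ge4$, and assume that every torsion element of $H_1(M;\bZ)$ has order at most two. Then every $f:M\to\bS^n$ with $\Sc>n(n-1)\,a_f$ on $M$ is null-homotopic.
\end{theorem}

The proof, given in Section~\ref{ss:stable}, combines established techniques (see \cite{Tony,LZ} for related uses of real $K$-theory). For maps $\bS^3\to\bS^2$ the same argument would only show that $h(f)$ is even, and it says nothing about odd torsion. Both limitations are overcome in Theorem~\ref{thm:three}. For $n\ge3$ we do not know whether the assumptions on torsion and on the spin structure can be removed.

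\subsection{Optimality}

The constants above cannot be lowered, even on simply connected manifolds.

\begin{proposition}\label{prop:sharp}
\mbox{}
\begin{enumerate}
\item[(i)] For every $c<4n(n+1)$ there is a metric on $\bS^{2n+1}$ with $\Sc>c$ for which the Hopf fibration satisfies $a_\pi=1$.
\item[(ii)] Let $M$ be any closed connected oriented three-manifold admitting positive scalar curvature, $q\in\bZ\setminus\{0\}$ and $0<c<2$. There are a metric on $M$ and a map $f:M\to\bS^2$ with $h(f)=q$ and $\Sc>c\,a_f$.
\item[(iii)] For $n\ge3$ and $0<c<n(n-1)$ there are a metric on $\bS^{n+1}$ and a homotopically non-trivial map $f:\bS^{n+1}\to\bS^n$ with $\Sc>c\,a_f$.
\end{enumerate}
\end{proposition}

Hence, for each non-zero Hopf invariant on $\bS^3$, the best constant in \eqref{eq:main} is exactly $2$, and by Theorem~\ref{thm:three} it is not attained.

\section{Twisted Dirac operators}

\subsection{The curvature term}

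Let $M$ be spin and let $E$ be a Hermitian bundle with a unitary connection of curvature $R^E$. Unless stated otherwise, bundles are always understood together with their connections. The twisted Dirac operator satisfies the Lichnerowicz formula \cite[Ch.~II, \S8]{LaMi}
\begin{equation}\label{eq:lich}
  D_E^2=\nabla^*\nabla+\tfrac14\Sc+\cR^E\,,\qquad
  \cR^E:=\sum_{i<j}c(e_i)c(e_j)\otimes R^E(e_i,e_j)\,,
\end{equation}
where $c$ is Clifford multiplication and $\{e_i\}$ is an orthonormal frame. We say that $E$ is \emph{admissible} if $\frac14\Sc+\cR^E>0$ at every point. In this case $D_E$ is invertible. Note that $\cR^E$ is linear in $R^E$ and is not affected by tensoring with a flat line bundle.

The following estimates are due to Llarull \cite{Llarull} and to Goette and Semmelmann \cite{GS}. We include the short proof. They are pointwise, so the spinor bundle $S_N$ of the target only needs to exist locally.

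\begin{lem}\label{lem:GS}
Let $f:M\to N$. On $f^*S_N$, and hence on each of its parallel subbundles, the following holds.
\begin{enumerate}
\item[(i)] If $N$ is a unit sphere, then $\cR\ge-\frac14\sum_{i\ne j}\lambda_i\lambda_j$.
\item[(ii)] If $N$ has non-negative curvature operator, then $\cR\ge-\frac14(\Sc_N\circ f)\,a_f$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the curvature operator of $N$ at $f(x)$ as $\sum_p\mu_p\,w_p\otimes w_p$, with orthonormal two-forms $w_p$. Then $\Sc_N=2\sum_p\mu_p$ and
\[
  \cR=\pm\tfrac12\sum_p\mu_p\,X_pY_p\,,\qquad
  X_p:=c(f^*w_p)\otimes1\,,\quad Y_p:=1\otimes c(w_p)\,,
\]
where the sign only depends on conventions. For the sphere $\mu_p=1$, and we take the $w_p$ to be the wedge products of singular vectors of $df$. Then $\sum_p\|X_pY_p\|=\sum_{i<j}\lambda_i\lambda_j$, which gives (i).

For (ii) we may assume $a:=a_f(x)>0$. The operators $X_p$ and $Y_p$ commute and are skew-Hermitian, so $\pm2X_pY_p\ge a^{-1}X_p^2+aY_p^2$ for both signs. For a two-form $\beta$ one has $c(\beta)^2=-|\beta|^2+c(\beta\wedge\beta)$, and $\sum_p\mu_p\,w_p\wedge w_p=0$ by the Bianchi identity. Since $\mu_p\ge0$ and $|f^*w_p|\le a$, we obtain
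\[
  4\cR\ge-\sum_p\mu_p\big(a^{-1}|f^*w_p|^2+a\big)\ge-a\Sc_N\,.\qedhere
\]
\end{proof}

\subsection{Eta invariants}

Let $\dim M$ be odd. We denote by
\[
  \xi(E):=\tfrac12\big(\eta(D_E)+\dim\ker D_E\big)\in\bR
\]
the reduced eta invariant. It is additive under direct sums and depends only on the isomorphism class of $E$ as a bundle with connection. A piecewise smooth path $\cP=(\nabla^t)_{t\in[0,1]}$ of unitary connections defines a connection $\widetilde\nabla$ over $[0,1]\times M$, and we set
\[
  \tau(\cP):=\int_{[0,1]\times M}\widehat A(M)\wedge\ch(\widetilde\nabla)\,.
\]
We need two standard consequences of the Atiyah--Patodi--Singer index theorem, see \cite[\S4]{APS1} and \cite[\S7]{APS3}.

\begin{proposition}\label{prop:APS}
There is a sign $\epsilon=\pm1$, depending only on the dimension and on conventions, with the following properties.
\begin{enumerate}
\item[(i)] If the twisted Dirac operator is invertible at every point of the path $\cP$, then $\xi(\nabla^1)-\xi(\nabla^0)=\epsilon\,\tau(\cP)$.
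\item[(ii)] If $M$ bounds a compact spin manifold $Z$ and $E$ extends to $Z$, with metric and connection of product type near $M$, then $\xi(E)\equiv\epsilon\int_Z\widehat A(Z)\wedge\ch(E)$ modulo $\bZ$.
\end{enumerate}
\end{proposition}

We stress that (i) is an identity between real numbers, because there is no spectral flow.

\subsection{Two deformations of the tautological connection}

Let $L\to\CP^n$ be the tautological line bundle and $Q:=L^\perp$, with the connections obtained by projection from the trivial bundle $\bC^{n+1}$. The curvature of $L$ is $2\pi i\,\Omega$, and $\ext^nQ\cong L^{-1}$. For $0\le j\le n+1$ we have the orthogonal splitting
\begin{equation}\label{eq:split}
  \ext^j\bC^{n+1}=E_j:=\ext^jQ\oplus\big(L\otimes\ext^{j-1}Q\big)\,,
\end{equation}
where exterior powers of $Q$ of order $-1$ or $n+1$ are zero. The trivial connection is $\nabla^{E_j}+\theta$, with $\theta$ off-diagonal. The first deformation is the linear interpolation
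\[
  \nabla^t:=\nabla^{E_j}+t\,\theta\,,\qquad t\in[0,1]\,.
\]
Paths of this kind underlie the spectral flow proofs of Llarull's theorem \cite{LSW,Baer}.

\begin{lem}\label{lem:split}
Let $f:M\to\CP^n$ and let $W$ be a line bundle on $M$. The path $f^*\nabla^t\otimes\nabla^W$ has $\tau=0$, and its curvature is
\begin{equation}\label{eq:convex}
  (1-t^2)\,R^{f^*E_j\otimes W}+t^2\,R^W\,.
\end{equation}
\end{lem}

\begin{proof}
The curvature of $\nabla^t$ is $R^{E_j}+t\,d^{\nabla}\theta+t^2\,\theta\wedge\theta$. The middle term is off-diagonal and the other two are block diagonal. Since the sum vanishes at $t=1$, we have $d^\nabla\theta=0$ and $\theta\wedge\theta=-R^{E_j}$. This gives \eqref{eq:convex}.

Next, $\tau=\int_M\widehat A(M)\wedge\ch(W)\wedge f^*\sigma$, where $\sigma$ is obtained by integrating over $[0,1]$ the Chern character form of $(\nabla^t)$ on $[0,1]\times\CP^n$. The form $\sigma$ has only components of odd degree and is invariant under $U(n+1)$. At each point of $\CP^n$ some element of $U(n+1)$ acts on the tangent space as $-1$. Hence $\sigma=0$.
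\end{proof}

The second deformation only exists on $M$. Set $\cL:=f^*L$. If $f^*\Omega=db$, we define
\begin{equation}\label{eq:scale}
  \cL_s:=\big(\cL,\ \nabla^\cL-2\pi i(1-s)\,b\big)\,,\qquad s\in[0,1]\,.
\end{equation}
Then $\cL_1=\cL$ and $R^{\cL_s}=s\,R^\cL$. In particular $\cL_0$ is flat.

\begin{lem}\label{lem:finite}
The primitive $b$ can be chosen so that some positive power of $\cL_0$ is trivial as a flat bundle.
\end{lem}

\begin{proof}
The class $c_1(\cL)$ is torsion. Hence $\cL_0^k$ is smoothly trivial for some $k\ge1$, with connection $d+2\pi i\beta$ for a closed real one-form $\beta$. It suffices to replace $b$ by $b+\beta/k$.
\end{proof}

\section{The three-dimensional case}\label{sec:three}

In this section we prove Theorem~\ref{thm:three} and Corollary~\ref{cor:spectral}. Since $M$ is an oriented three-manifold, it is spin, and we fix a spin structure. Tensor products of line bundles are written multiplicatively. Here $Q\cong L^{-1}$, and $R^\cL=\frac i2f^*\omega$. If $U$ is the vector field dual to $*f^*\omega$, then $|U|=a_f$ and
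\begin{equation}\label{eq:R3}
  \cR^{\cL}=-\cR^{\cL^{-1}}=\pm\tfrac i2\,c(U)
\end{equation}
has eigenvalues $\pm\frac12a_f$. Note that $U$ spans $\ker df$ wherever $a_f>0$.

\subsection{The case of equality}

Under \eqref{eq:main} a harmonic spinor with values in $\cL^{\pm1}V$, with $V$ flat, is parallel. As in Moroianu's description of parallel spin$^c$ spinors \cite{Moroianu}, this forces a splitting.

\begin{proposition}\label{prop:rigid}
Under the assumptions of Theorem~\ref{thm:three}, suppose that $D_{\cL V}$ or $D_{\cL^{-1}V}$ has a non-trivial kernel for some flat line bundle $V$. Then alternative (ii) holds.
\end{proposition}

\begin{proof}
Let $\psi\neq0$ be in the kernel. By \eqref{eq:main} and \eqref{eq:R3}, $\frac14\Sc+\cR\ge0$. Thus \eqref{eq:lich} gives $\nabla\psi=0$ and $\langle(\frac14\Sc+\cR)\psi,\psi\rangle=0$ at every point. We normalize $|\psi|=1$ and define a real vector field $\nu$ by $\langle\nu,X\rangle:=\langle ic(X)\psi,\psi\rangle$. It is parallel and $|\nu|\le1$. By \eqref{eq:R3},
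\[
  \tfrac12\Sc=|\langle\nu,U\rangle|\le a_f\le\tfrac12\Sc\,.
\]
Therefore $\Sc=2a_f>0$, and $\nu$ is a parallel unit vector field spanning $\ker df$.

The universal cover of $M$ then splits as $\Sigma\times\bR$, with $\nu=\partial_t$. The surface $\Sigma$ is complete and simply connected, with curvature $K=\frac12\Sc$ bounded away from zero, so it is a sphere. The lift of $f$ has the form $(x,t)\mapsto\varphi(x)$ with $a_\varphi=K>0$. Hence $\varphi$ is a local diffeomorphism onto $\bS^2$, and thus a diffeomorphism. A deck transformation preserves $\nu$, so it has the form $(x,t)\mapsto(\gamma(x),t+\ell)$. It also preserves the lift of $f$, so $\varphi\circ\gamma=\varphi$ and $\gamma$ is the identity. The statement follows.
\end{proof}

\subsection{A difference equation for eta invariants}

We now consider the complementary situation:
\begin{equation}\label{eq:inv}
  \mbox{$D_{\cL V}$ and $D_{\cL^{-1}V}$ are invertible for every flat line bundle $V$.}
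\end{equation}

\begin{proposition}\label{prop:difference}
Under the assumptions of Theorem~\ref{thm:three} and \eqref{eq:inv}, the form $f^*\Omega$ is exact and $h(f)=0$. Moreover, with $\cL_0$ as in Lemma~\ref{lem:finite},
\begin{equation}\label{eq:shift}
  \xi(\cL_0V)=\xi(V)\qquad\mbox{for every flat line bundle $V$.}
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi:M\to\bR/\bZ$ be any map, and consider the flat line bundles $V_t:=(\bC,\,d+2\pi it\,d\phi)$. The endpoints of the path $\cL V_t$, $t\in[0,1]$, are gauge equivalent. By \eqref{eq:inv} and Proposition~\ref{prop:APS}(i),
\[
  0=\tau=\int_{[0,1]\times M}\tfrac12\big(f^*\Omega+dt\wedge d\phi\big)^2=\int_Md\phi\wedge f^*\Omega\,.
\]
The classes $[d\phi]$ span $H^1(M;\bR)$, so $f^*\Omega$ is exact by Poincar\'e duality.

Choose $b$ as in Lemma~\ref{lem:finite} and fix a flat line bundle $V$. We concatenate two paths of connections of rank two,
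\begin{equation}\label{eq:path}
  V\oplus V\ \longrightarrow\ \cL V\oplus\cL^{-1}V\ \longrightarrow\ \cL_0V\oplus\cL_0^{-1}V\,.
\end{equation}
The first is the path of Lemma~\ref{lem:split}, with $n=j=1$ and $W=V$, run backwards. The second is $\cL_sV\oplus\cL_s^{-1}V$, with $s$ decreasing from $1$ to $0$. All along \eqref{eq:path} the curvature is $\kappa$ times that of $\cL\oplus\cL^{-1}$, where $\kappa=1-t^2$ on the first part and $\kappa=s$ on the second. When $\kappa<1$, \eqref{eq:main} and \eqref{eq:R3} give
\[
  \tfrac14\Sc+\cR\ge\tfrac14(1-\kappa)\Sc>0\,.
\]
The value $\kappa=1$ occurs only at the junction, where \eqref{eq:inv} applies. Hence the Dirac operator is invertible along the whole path.

The first part has $\tau=0$ by Lemma~\ref{lem:split}. On the second, the Chern forms of the two summands are $\mp d(sb)$. The component of degree four of the Chern character is therefore $2s\,ds\wedge b\wedge db$, and $\tau=-h(f)$. Proposition~\ref{prop:APS}(i) yields
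\begin{equation}\label{eq:second}
  \xi(\cL_0V)-2\,\xi(V)+\xi(\cL_0^{-1}V)=-\epsilon\,h(f)\,.
\end{equation}

We apply \eqref{eq:second} with $V$ replaced by $\cL_0^mV$, $m\in\bZ$. The sequence $x_m:=\xi(\cL_0^mV)$ has the constant second difference $-\epsilon\,h(f)$, and it is periodic by Lemma~\ref{lem:finite}. Summing over a period gives $h(f)=0$. Then $x_m$ is affine and periodic, hence constant. This is \eqref{eq:shift}.
\end{proof}

\subsection{Torsion classes}

To exploit \eqref{eq:shift} we use the known relation between eta invariants of flat line bundles and the linking form (cf.\ \cite{APS2}), in the following form.

\begin{lem}\label{lem:linking}
Let $V$ and $W$ be flat line bundles on $M$, and let $\gamma\in H_1(M;\bZ)$ be Poincar\'e dual to $c_1(W)$. Then
\begin{equation}\label{eq:linking}
  \exp\Big(2\pi i\big[\xi(VW)-\xi(V)-\xi(W)+\xi(\bC)\big]\Big)=\hol_V(\gamma)^{\pm1}\,.
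\end{equation}
\end{lem}

\begin{proof}
Let $B:=\CP^\infty\times\CP^\infty$. The spin bordism group $\Omega_3^{\mathrm{spin}}(B)$ vanishes. Indeed, the only non-zero term of total degree three in the Atiyah--Hirzebruch spectral sequence is $H_2(B;\bZ_2)$. The differential into it from $H_4(B;\bZ)$ is reduction modulo $2$ followed by the dual of $Sq^2$. It is onto, because $Sq^2$ is injective on $H^2(B;\bZ_2)$.

Thus $M$ bounds a compact spin manifold $Z$ over which $V$ and $W$ extend as smooth bundles. We extend the connections so that they are of product type near $M$, and denote by $v$ and $w$ their Chern forms. These vanish near $M$. Since $(e^v-1)(e^w-1)=v\wedge w$ on $Z$, Proposition~\ref{prop:APS}(ii) shows that the bracket in \eqref{eq:linking} equals $\epsilon\int_Zv\wedge w$ modulo $\bZ$.

Let $\Gamma\subset Z$ be the zero set of a generic section of $W$. It is an oriented surface dual to $c_1(W)$, and its boundary represents $\pm\gamma$. As $v$ is closed and supported in the interior, $\int_Zv\wedge w=\int_\Gamma v$. Finally, $\exp(2\pi i\int_\Gamma v)$ is the holonomy of $V$ along $\partial\Gamma$, up to inversion.
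\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
In case (ii) the map $f$ has degree $\pm1$ on $\Sigma$, so the two alternatives exclude each other. By Proposition~\ref{prop:rigid} it remains to show that \eqref{eq:inv} implies (i).

Take $W=\cL_0$ in Lemma~\ref{lem:linking}. Using \eqref{eq:shift} for $V$ and for the trivial bundle, we see that the bracket in \eqref{eq:linking} is zero. Hence $\hol_V(\gamma)=1$ for every flat line bundle $V$. Every character of $H_1(M;\bZ)$ is such a holonomy, and characters separate points. Therefore $\gamma=0$, that is, $c_1(\cL)=0$ in $H^2(M;\bZ)$.

Consequently $\cL\subset M\times\bC^2$ has a section of unit length. This is a map $F:M\to\bS^3$ with $f=\pi\circ F$. By Proposition~\ref{prop:difference}, $\deg F=\pm h(f)=0$. Hopf's degree theorem shows that $F$ is null-homotopic, and so is $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
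Suppose that the lowest eigenvalue is positive. Then there is a smooth function $a\ge a_f$ such that $-8\Delta+\Sc-2a$ still has a positive lowest eigenvalue $\mu$. Let $u>0$ be a corresponding eigenfunction, and multiply the metric by $u^4$. The new scalar curvature is $u^{-4}(2a+\mu)$ and the new area dilation is $u^{-4}a_f$. Thus \eqref{eq:main} holds strictly, which excludes alternative (ii). Then $f$ is null-homotopic, a contradiction.

It follows that some $u\ne0$ satisfies
\[
  \int_M\big(8|\nabla u|^2+\Sc u^2\big)\le2\int_Ma_fu^2\le2\,\|a_f\|_{L^{3/2}}\|u\|_{L^6}^2\,,
\]
which is the first inequality in \eqref{eq:yamabe}. The second follows from it and from $|df|^2+a_f^2\ge2a_f+a_f^2\ge(2a_f)^{3/2}$.
\end{proof}

\section{Higher dimensions}

\subsection{Maps to complex projective space}\label{ss:cpn}

The second difference \eqref{eq:second} is now replaced by a difference of order $n+1$. What makes this possible is that, after a suitable twist, the two summands in \eqref{eq:split} are consecutive components of the spinor bundle of $\CP^n$.

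\begin{proof}[Proof of Theorem~\ref{thm:cpn}]
Choose $b$ as in Lemma~\ref{lem:finite}. Passing to a finite cover preserves \eqref{eq:cpn} and multiplies $h(f)$ by the number of sheets. We may therefore assume that $\cL_0$ is trivial. Then $\cL=(\bC,\,d+2\pi ib)$, and we can define real powers
\[
  \cL^s:=(\bC,\,d+2\pi isb)\,,\qquad s\in\bR\,.
\]

The holomorphic tangent bundle of $\CP^n$ is $Q\otimes L^{-1}$ and its canonical bundle is $L^{n+1}$. Its spinor bundle is thus locally the parallel direct sum of the bundles $\ext^jQ\otimes L^{s_j}$, $0\le j\le n$, where $s_j:=\frac{n+1}2-j$. Set
\[
  \cS_j:=f^*\ext^jQ\otimes\cL^{s_j}\quad(0\le j\le n)\,,\qquad\cS_{-1}=\cS_{n+1}:=0\,.
\]
The curvature operator of $\CP^n$ is non-negative. By Lemma~\ref{lem:GS}(ii) and \eqref{eq:cpn}, each $\cS_j$ is admissible. Since $\cS_0=\cL^{(n+1)/2}$ and $\cS_n\cong\cL^{-(n+1)/2}$, by convexity $\cL^s$ is admissible for all $|s|\le\frac{n+1}2$. Proposition~\ref{prop:APS}(i), applied to the path $t\mapsto\cL^{ts}$, gives for such $s$
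\begin{equation}\label{eq:poly}
  \xi(\cL^s)=\xi(\bC)+\epsilon\sum_{k=1}^{n+1}\frac{(-s)^k}{k!}\int_M\widehat A(M)\wedge b\wedge(db)^{k-1}\,.
\end{equation}
The right-hand side is a polynomial in $s$ in which the coefficient of $s^{n+1}$ is $\pm h(f)/(n+1)!$.

Now let $0\le j\le n+1$, so that $|s_j|\le\frac{n+1}2$. Since $s_{j-1}=s_j+1$, we have $f^*E_j\otimes\cL^{s_j}=\cS_j\oplus\cS_{j-1}$. Lemma~\ref{lem:split} joins this bundle to the sum of $\binom{n+1}j$ copies of $\cL^{s_j}$ by a path with $\tau=0$. Both endpoints are admissible, so the whole path is admissible by \eqref{eq:convex}. Hence
\[
  \xi(\cS_j)+\xi(\cS_{j-1})=\binom{n+1}{j}\,\xi(\cL^{s_j})\,.
\]
We take the alternating sum over $j=0,\dots,n+1$. The left-hand side telescopes to zero. The right-hand side is the difference of order $n+1$ of the polynomial \eqref{eq:poly}, which equals $\pm h(f)$.
\end{proof}

\subsection{Maps to spheres}\label{ss:stable}

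We use a suspension by large tori, as in \cite{Llarull}. Let $\bT^k:=\bR^k/\bZ^k$. For each $k\ge1$ there is a map
\[
  \chi:\bS^n\times\bT^k\to\bS^{n+k}
\]
such that every $\chi(\cdot,t)$ is $1$-Lipschitz and some regular value has exactly one preimage $(y,t_0)$. Indeed, for $k=1$ let $\vartheta:[0,1]\to[0,2\pi]$ be non-decreasing and equal to $0$, $\pi$, $2\pi$ near $0$, $\frac12$, $1$, with $\vartheta'>0$ where $\vartheta=\pi/2$. Fix $x_0\ne-y$ in $\bS^n$ and set
\[
  \chi(x,t):=\begin{cases}(x\sin\vartheta(t),\,\cos\vartheta(t))&\mbox{if}\quad t\le\frac12\,,\\(x_0\sin\vartheta(t),\,\cos\vartheta(t))&\mbox{if}\quad t\ge\frac12\,.\end{cases}
\]
The general case follows by iteration, and $y$ can be prescribed.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $y$ be a regular value of $f$, let $\Gamma:=f^{-1}(y)$ with its normal framing, and let $\gamma:=[\Gamma]\in H_1(M;\bZ)$.

We start with an observation. Let $X$ be the product of a finite cover of $M$ with a flat torus, and let $G:=\chi(f,\Theta):X\to\bS^{n+k}$, where $\Theta:X\to\bT^k$ satisfies $\|d\Theta\|\le\delta$. Up to an error $O(\delta)$, the differential $dG$ is the composition of $df$ with a contraction, and $df$ has rank at most $n$. The singular values of $dG$ therefore satisfy
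\[
  \sum_{i\ne j}\lambda_i\lambda_j\le n(n-1)\,a_f+O(\delta)\,,
\]
uniformly in $X$. If $n+k$ is even and $\delta$ is small, Lemma~\ref{lem:GS}(i) shows that the pull-backs $G^*S^\pm$ of the half-spinor bundles are admissible.

\emph{The class $\gamma$ is torsion.} Otherwise there is $\phi:M\to\bT^1$ such that $(f,\phi):M\to\bS^n\times\bT^1$ has non-zero degree. On the $m$-fold cover
\[
  M_m:=\{(x,t)\in M\times\bT^1:\phi(x)=mt\}\,,
\]
which may be disconnected, the map $\phi_m(x,t):=t$ satisfies $|d\phi_m|=|d\phi|/m$, and $(f,\phi_m)$ has the same degree as $(f,\phi)$. Choose $k$ with $n+k$ even, and take $X:=M_m\times\bT^{k-1}$ and $\Theta:=(\phi_m,\mathrm{id})$. If $m$ and the metric of the torus factor are large, then $G^*S^\pm$ are admissible. But their indices differ by $\pm2\deg G\ne0$, by the Atiyah--Singer theorem. This is a contradiction.

\emph{The link $\Gamma$ is a spin boundary.} The spin structure of $M$ and the framing define a class $[\Gamma]_{\mathrm{spin}}\in\Omega_1^{\mathrm{spin}}=\bZ_2$. Choose $k\ge1$ with $n+k\equiv0$ modulo $8$. Take $X:=M\times\bT^k$ with a large torus factor, and let $\Theta$ be the projection. We recall that for a real bundle $E$ on a closed spin manifold of dimension $8l+1$, the parity of $\dim\ker D_{E\otimes\bC}$ equals the direct image of $[E]$ in $KO^{-1}(\mathrm{pt})=\bZ_2$ \cite{AS5,LaMi}. The bundle $S^+$ is the complexification of a real bundle $S^+_\bR$, and $\beta:=[S^+_\bR]-\operatorname{rank}S^+_\bR$ generates $\widetilde{KO}(\bS^{n+k})$. Both $G^*S^+$ and the trivial bundle are admissible, so the direct image of $G^*\beta$ vanishes. On the other hand, up to sign, $G^*\beta$ is the Thom class of the framed regular fibre $\Gamma\times\{t_0\}$ of $G$. Its direct image is therefore $[\Gamma]_{\mathrm{spin}}$, which is thus zero.

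\emph{Conclusion.} The last step applies to every spin structure on $M$. Changing the spin structure by $z\in H^1(M;\bZ_2)$ changes $[\Gamma]_{\mathrm{spin}}$ by $\langle z,\gamma\rangle$. Hence $\gamma=2\gamma'$ for some $\gamma'\in H_1(M;\bZ)$. Since $\gamma$ is torsion, so is $\gamma'$, and the assumption on $H_1(M;\bZ)$ gives $\gamma=0$. For spin manifolds of dimension $n+1\ge4$, the pair $(\gamma,[\Gamma]_{\mathrm{spin}})$ is a complete invariant of the homotopy class of $f$ \cite{KMT,Konstantis}. Therefore $f$ is null-homotopic.
\end{proof}

\section{Optimality of the constants}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) Let $g_\varepsilon$ be the Berger metric obtained from the round metric of $\bS^{2n+1}$ by multiplying the length of the Hopf fibres by $\varepsilon$. Then $\pi$ is a Riemannian submersion, so $a_\pi=1$, and by \cite[\S9.G]{Besse}
\[
  \Sc=4n(n+1)-2n\varepsilon^2\,.
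\]
It suffices to take $\varepsilon$ small.

For the other two statements we fix $p\in\bS^n$ and $\delta>0$. There is a $(1+\delta)$-Lipschitz map $\varphi_\delta:\bS^n\to\bS^n$, homotopic to the identity, which is equal to $p$ near $p$ and to the identity on the opposite hemisphere. To obtain it, replace the distance $r$ from $p$ by $\zeta(r)\,r$, where $\zeta=0$ near $0$, $\zeta=1$ for $r\ge\pi/2$, and $0\le r\zeta'(r)\le\delta$. We also use the surgery theorem of Gromov and Lawson \cite{GL80}: positive scalar curvature is preserved by surgeries of codimension at least three, and the metric is changed only in an arbitrarily small neighbourhood of the surgery sphere.

(ii) Regard the Hopf fibration as a map from $(\bS^3,g_\varepsilon)$ to the unit sphere. Its area dilation is then $4$, while $\Sc=8-2\varepsilon^2$. For small $\varepsilon$ and $\delta$, the map $\varphi_\delta\circ\pi$ satisfies the required inequality, has Hopf invariant $\pm1$, and equals $p$ on an open set. Take the connected sum of $M$, with a metric of positive scalar curvature, and of $|q|$ suitably oriented copies of $(\bS^3,g_\varepsilon)$. We perform it inside these open sets and extend the map by the constant $p$. Where the map is locally constant the inequality reduces to $\Sc>0$, so it holds everywhere. The integrals \eqref{eq:hopf} add up to $q$.

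(iii) On the product $\bS^n\times\bS^1$ consider $f(x,t):=\varphi_\delta(x)$. For small $\delta$ it satisfies $\Sc>c\,a_f$, and it is constant near $\{p\}\times\bS^1$. We perform surgery on this circle, which has codimension $n\ge3$, and extend $f$ by $p$. As before, the inequality is preserved. There are two framings for the surgery. They are exchanged by the diffeomorphism $(x,t)\mapsto(A_tx,t)$, where $A_t$ is a non-contractible loop of rotations fixing $p$. Both surgeries therefore produce $\bS^{n+1}$. The two resulting maps have as regular fibre the unknotted circle $\{-p\}\times\bS^1$, with its two different normal framings. By the Pontryagin--Thom construction, one of them represents the non-trivial element of $\pi_{n+1}(\bS^n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APS1}
M.~F. Atiyah, V.~K. Patodi, and I.~M. Singer.
\newblock Spectral asymmetry and {R}iemannian geometry. {I}.
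\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 77:43--69, 1975.

\bibitem{APS2}
M.~F. Atiyah, V.~K. Patodi, and I.~M. Singer.
\newblock Spectral asymmetry and {R}iemannian geometry. {II}.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 78:405--432, 1975.

\bibitem{APS3}
M.~F. Atiyah, V.~K. Patodi, and I.~M. Singer.
\newblock Spectral asymmetry and {R}iemannian geometry. {III}.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 79:71--99, 1976.

\bibitem{AS5}
M.~F. Atiyah and I.~M. Singer.
\newblock The index of elliptic operators. {V}.
\newblock {\em Ann. of Math. (2)}, 93:139--149, 1971.

\bibitem{Baer}
C.~B\"ar.
\newblock Dirac eigenvalues and the hyperspherical radius.
\newblock Preprint, 2024.

\bibitem{Besse}
A.~L. Besse.
\newblock {\em Einstein manifolds}.
\newblock Springer-Verlag, Berlin, 1987.

\bibitem{BBN}
H.~Bray, S.~Brendle, and A.~Neves.
\newblock Rigidity of area-minimizing two-spheres in three-manifolds.
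\newblock {\em Comm. Anal. Geom.}, 18:821--830, 2010.

\bibitem{GS}
S.~Goette and U.~Semmelmann.
\newblock Scalar curvature estimates for compact symmetric spaces.
\newblock {\em Differential Geom. Appl.}, 16:65--78, 2002.

\bibitem{Gromov86}
M.~Gromov.
\newblock Large {R}iemannian manifolds.
\newblock In {\em Curvature and topology of {R}iemannian manifolds}, volume 1201 of {\em Lecture Notes in Math.} Springer, Berlin, 1986.

\bibitem{Gromov23}
M.~Gromov.
\newblock Four lectures on scalar curvature.
\newblock In {\em Perspectives in scalar curvature}, volume~1. World Scientific, 2023.

\bibitem{GL80}
M.~Gromov and H.~B. Lawson.
\newblock The classification of simply connected manifolds of positive scalar curvature.
\newblock {\em Ann. of Math. (2)}, 111:423--434, 1980.

\bibitem{GL83}
M.~Gromov and H.~B. Lawson.
\newblock Positive scalar curvature and the {D}irac operator on complete {R}iemannian manifolds.
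\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 58:83--196, 1983.

\bibitem{HSS}
T.~Hao, Y.~Shi, and Y.~Sun.
\newblock Llarull type theorems on complete manifolds with positive scalar curvature.
\newblock arXiv:2310.10173, 2023.

\bibitem{KMT}
R.~Kirby, P.~Melvin, and P.~Teichner.
\newblock Cohomotopy sets of 4-manifolds.
\newblock {\em Geom. Topol. Monogr.}, 18:161--190, 2012.

\bibitem{Konstantis}
P.~Konstantis.
\newblock A counting invariant for maps into spheres and for zero loci of sections of vector bundles.
\newblock {\em Abh. Math. Semin. Univ. Hambg.}, 90:183--199, 2020.

\bibitem{LaMi}
H.~B. Lawson and M.-L. Michelsohn.
\newblock {\em Spin geometry}.
\newblock Princeton University Press, 1989.

\bibitem{LSW}
Y.~Li, G.~Su, and X.~Wang.
\newblock Spectral flow, {L}larull's rigidity theorem in odd dimensions and its generalization.
\newblock arXiv:2306.06906, 2023.

\bibitem{LM}
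Y.~Liokumovich and D.~Maximo.
\newblock Waist inequality for 3-manifolds with positive scalar curvature.
\newblock In {\em Perspectives in scalar curvature}, volume~2. World Scientific, 2023.

\bibitem{Listing}
M.~Listing.
\newblock Scalar curvature on compact symmetric spaces.
\newblock arXiv:1007.1832, 2010.

\bibitem{Llarull}
M.~Llarull.
\newblock Sharp estimates and the {D}irac operator.
\newblock {\em Math. Ann.}, 310:55--71, 1998.

\bibitem{LZ}
S.~Lockman and R.~Zeidler.
\newblock Scalar curvature rigidity for products of convex hypersurfaces.
\newblock arXiv:2606.15710, 2026.

\bibitem{Moroianu}
A.~Moroianu.
\newblock Parallel and {K}illing spinors on {S}pin$^c$ manifolds.
\newblock {\em Comm. Math. Phys.}, 187:417--427, 1997.

\bibitem{OpenAI}
OpenAI.
\newblock Positive scalar curvature and uniform codimension-two width.
\newblock Preprint, \texttt{github.com/openai/math}, 2026.

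\bibitem{Pontryagin}
L.~Pontryagin.
\newblock A classification of mappings of the three-dimensional complex into the two-dimensional sphere.
\newblock {\em Mat. Sbornik N.S.}, 9:331--363, 1941.

\bibitem{Stern}
D.~Stern.
\newblock Scalar curvature and harmonic maps to $S^1$.
\newblock {\em J. Differential Geom.}, 122:259--269, 2022.

\bibitem{Tony}
T.~Tony.
\newblock Scalar curvature rigidity and the higher mapping degree.
\newblock {\em J. Funct. Anal.}, 288, 2025.

\bibitem{VK}
A.~F. Vakulenko and L.~V. Kapitanskii.
\newblock Stability of solitons in $S^2$ in the nonlinear $\sigma$-model.
\newblock {\em Dokl. Akad. Nauk SSSR}, 246:840--842, 1979.

\bibitem{WWXZ}
G.~Wang, J.~Wang, Z.~Xie, and B.~Zhu.
\newblock Scalar-mean rigidity theorem and {L}larull's theorem for nonspin manifolds.
\newblock arXiv:2609.15907, 2026.

\bibitem{WZ}
G.~Wang and M.~Zhang.
\newblock The sharp curl-{S}obolev inequality.
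\newblock arXiv:2607.23827, 2026.

\bibitem{Whitehead}
J.~H.~C. Whitehead.
\newblock An expression of {H}opf's invariant as an integral.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 33:117--123, 1947.

\end{thebibliography}
\end{document}
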